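\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\QI}{\mathcal{QI}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\PB}{\overline{\mathbf{B}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sz}{\operatorname{sz}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1} }
\newcommand{\state}[2]{\par\bigskip\noindent\textbf{#1} {\itshape #2}\par\medskip}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\done}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title{A finitely-presented solvable group that is its own quasi-isometry group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the quasi-isometry group of a finitely-generated group of upper-triangular $n\times n$ matrices, $n\geq3$, over a domain of Krull dimension at least two in which some prime is invertible. It is countable. We also determine when the analogous formula holds for $n=2$.

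As a consequence, for every $m$ there is an infinite metabelian group of type $F_m$ whose only quasi-isometries, up to bounded distance, are its left translations. No solvable group of type $F_\infty$ has these properties.
\end{abstract}

Write $\B_n$ and $\PB_n$ for the groups of upper-triangular matrices in $\mathbf{SL}_n$ and $\mathbf{PGL}_n$. Throughout, $R$ is a finitely-generated, integrally closed domain such that
\begin{quote}
(\emph{i}) the Krull dimension of $R$ is at least $2$;\\
(\emph{ii}) some prime number $p$ is invertible in $R$; and\\
(\emph{iii}) $R$ is a finite module over the subring generated by its units.
\end{quote}
Condition (\emph{ii}) is automatic in positive characteristic. Condition (\emph{iii}) says exactly that $\B_n(R)$ is finitely generated, so that it has a quasi-isometry group $\QI(\B_n(R))$.

\state{Theorem A.}{If $n\geq3$, then
$$\QI\big(\B_n(R)\big)\cong\PB_n(R)\rtimes\big(\Aut(R)\times\Z/2\Z\big).$$}

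Here $\Aut(R)$ is the group of ring automorphisms, and $\Z/2\Z$ acts by the diagram automorphism. When $n=2$, the group $\PB_2(R)=R\rtimes R^\times$ is metabelian, and we have

\state{Theorem B.}{The natural map $\PB_2(R)\rtimes\Aut(R)\to\QI(\B_2(R))$ is an isomorphism if and only if every finite-index subgroup of $R^\times$ generates the fraction field of $R$.}

\head{How small a quasi-isometry group can be.}A group always acts on itself by left translations. The following theorem says that a solvable group need have no other quasi-isometries, and it finds the exact range of finiteness properties in which this can happen.

\state{Theorem C.}{For every $m$ there is an infinite metabelian group $\Gamma$ of type $F_m$ for which $\Gamma\to\QI(\Gamma)$ is an isomorphism. A finitely-presented example is $\PB_2(R)$ with
$$R=\Z\Big[X,\ \frac1{2X(X+1)(X^2+2)}\Big].$$
On the other hand, every infinite solvable group of type $F_\infty$ has an uncountable quasi-isometry group.}

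In particular, ``metabelian'' cannot be replaced by ``abelian'' or ``polycyclic''. We also obtain quasi-isometric rigidity.

\state{Corollary D.}{Suppose that $n\geq3$, or that $n=2$ and the condition in Theorem B holds. Then any finitely-generated group quasi-isometric to $\B_n(R)$ is, modulo a finite normal subgroup, commensurable with $\PB_n(R)$.}

\head{Rings of dimension one.}Farb-Mosher computed the quasi-isometry group of $\B_2(\Z[1/p])$, which is infinite dimensional \cite{FM1}, and asked for which solvable groups this is so \cite{FM2}. Our starting point is the following example \cite{Wo}.

\state{Theorem E. (Wortman)}{For $n\geq3$,
$$\QI\big(\B_n(\Z[1/p])\big)\cong\big(\PB_n(\R)\times\PB_n(\Q_p)\big)\rtimes\Z/2\Z.$$}

Theorem A carries this computation from $\Z[1/p]$ to $\Z[1/p]$-algebras of every higher dimension. There the completions disappear, and the product of Lie groups shrinks to a countable group. We do not address Wortman's conjectures about other rings of dimension one.

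\head{Heights and flats.}Wortman's proof uses a symmetric space and a Euclidean building. We argue in the group itself. We first show that a quasi-isometry respects the projection to the diagonal subgroup, up to a sublinear error. Height-respecting theorems were proved for Sol and lamplighter groups by Eskin-Fisher-Whyte \cite{EFW}, from whom we take the idea of averaging over F\o lner sets, and for larger classes of solvable Lie groups by Peng \cite{Pe} and in \cite{OAI}. Our argument is a count that works only in dimension $k\geq2$. Horizontal moves of length about $t$ generate about $\exp(t^k)$ points, whereas a ball of radius $t$ holds only about $\exp(t)$. The count uses an isoperimetric argument of Erschler \cite{Er}. The effect of Krull dimension on the geometry of metabelian groups was studied, through random walks, by Jacoboni \cite{Ja}.

We then show that the cosets of the diagonal subgroup are permuted, and identify the permutation by examining squares of cosets. This follows the outline of Genevois-Tessera \cite{GT} for lamplighters over one-ended groups. Their groups are not finitely presented, and they use that fact to show that cosets are preserved. The proof of Theorem B also borrows an argument of Kari-Szabados \cite{KS}.

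\head{Notation.}We let $K$ be the fraction field of $R$, $k$ its Krull dimension, $Q=R^\times$, and $R^0$ the subring generated by $Q$. We put $\Gamma=\PB_n(R)$ and
$$G=\Gamma\rtimes\big(\Aut(R)\times\Z/2\Z\big),$$
omitting the factor $\Z/2\Z$ when $n=2$.

\head{Outline of paper.}Section 1 contains estimates for the word metric on $\Gamma$. Section 2 embeds $G$ in $\QI(\Gamma)$, and Section 3 proves Theorems A and B. Theorem C and Corollary D are proved in Section 4, which ends with comments on the hypotheses. Until Section 3.4 we allow any $n\geq2$.

\section{The geometry of $\B_n(R)$}

\head{Quasi-isometries.}A map $\phi$ is a \emph{$\kappa$-quasi-isometry} if its image is $\kappa$-dense and
$$\kappa^{-1}d(x,y)-\kappa\leq d(\phi(x),\phi(y))\leq\kappa\,d(x,y)+\kappa .$$
It has a coarse inverse $\bar\phi$ whose constants depend only on $\kappa$. The group $\QI(\Gamma)$ consists of the self quasi-isometries of $\Gamma$, two being identified if they are a bounded distance apart.

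Unless we say otherwise, the constants in $O(\cdot)$ and the rates in $o(\cdot)$ depend only on $R$, $n$, $\kappa$, and the choices fixed in this section. In particular they are uniform in $\phi$ and in all base points. Word length is written $|\cdot|$, and cardinality is written $\#$.

\subsection{Coordinates}

The group $Q$ is finitely generated \cite[Ch.~2]{La}. Hence $\B_n(R)\to\Gamma$ has finite kernel and finite-index image, and we may work with $\Gamma$. We have $\Gamma=U\rtimes A$, with $U$ unipotent and $A\cong Q^{n-1}$ diagonal. We call the projection $\pi:\Gamma\to A$ the \emph{height}.

A \emph{root} $\alpha$ is a position above the diagonal. It determines elementary matrices $e_\alpha(a)$ and a surjection $\alpha:A\to Q$ with $qe_\alpha(a)q^{-1}=e_\alpha(\alpha(q)a)$. We abbreviate $e_{(i,i+1)}$ to $e_i$. Let $U_j\leq U$ consist of the matrices whose first $j-1$ superdiagonals vanish. Then $U_1=U$, $U_n=1$, and $[U,U_j]\leq U_{j+1}$.

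Fix finitely many generators $r_1=1,r_2,\dots$ of $R$ as an $R^0$-module. We generate $\Gamma$ by the $e_\alpha(r_i)$ together with a finite generating set of $A$.

Choose $\xi_1,\dots,\xi_k\in Q$ as follows. In positive characteristic they are a transcendence basis of $K$. In characteristic zero, $\xi_1,\dots,\xi_{k-1}$ are a transcendence basis and $\xi_k=p^2$. They generate a polynomial ring $P$ over a prime field or over $\Z$. The set
$$S_t=\{\xi_1^{m_1}\cdots\xi_k^{m_k}\mid 0\leq m_i<t\}$$
has $t^k$ elements, and $|e_\alpha(a)|=O(t)$ for $a\in S_t$. It is \emph{independent} in the sense that a sum $\sum_{a\in S_t}\epsilon_aa$ with $\epsilon_a\in\{0,\pm1\}$ determines the set $\{a\mid\epsilon_a\neq0\}$.

\subsection{Size}

We use a size function of the kind familiar from transcendence theory. If $N$ is an element of $P$ or a matrix over $P$, let $\|N\|$ be the larger of its total degree and the logarithm of the sum of the absolute values of all its coefficients. The second quantity is omitted in positive characteristic, and $\|0\|=0$. Gelfond's inequality \cite[\S1.6]{BG} gives $\|f\|=O(\|f'\|)$ whenever $f$ divides $f'\neq0$ in $P$.

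Fix a basis of $K$ over the fraction field of $P$, and let $M(a)$ be the matrix of multiplication by $a$. There is a nonzero $\delta\in P$ such that $M(a)$ has entries in $P[1/\delta]$ for all $a\in R$. The \emph{size} of $a\in R$ is
$$\sz(a)=\min\{\,m+\|\delta^mM(a)\| \mid m\geq1,\ \delta^mM(a)\text{ has entries in }P\,\}.$$

\state{Lemma 1.2(a).}{\\
\emph{(1)} $\sz(ab)\leq\sz(a)+\sz(b)$, and a sum of $N$ elements of size at most $t$ has size $O(t+\log N)$.\\
\emph{(2)} There are at most $\exp(O(t^k))$ elements of size at most $t$.\\
\emph{(3)} If $a\neq0$, then $\sz(b)=O(\sz(a)+\sz(ab))$.\\
\emph{(4)} If $q\in Q$, then $|q|=O(\sz(q))$.}

\pf Parts (1) and (2) are immediate.

For (3), let $t=\sz(a)+\sz(ab)$. Choose $m\leq t$ so that $N=\delta^mM(a)$ and $N'=\delta^mM(ab)$ have entries in $P$ and norm $O(t)$. Then $\det(N)M(b)=\operatorname{adj}(N)N'$. A prime of $P$ divides $\det N$ at most $O(t)$ times, and only primes dividing $\delta$ occur in the denominators of $M(b)$. So $\delta^{m'}M(b)$ has entries in $P$ for some $m'=O(t)$. Gelfond's inequality bounds their norms by $O(t)$.

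For (4), the function $\nu(q)=\lim_m\big(\sz(q^m)+\sz(q^{-m})\big)/m$ extends to a seminorm on $Q\otimes\R$, and $\nu(q)=O(\sz(q))$ by (1) and (3). We must show that $\nu$ is a norm. By Minkowski's theorem it suffices that only finitely many $q\in Q$ have $\nu(q)<1$.

For such a $q$ and all large $m$, the matrix $(\delta M(q))^m$ has entries in $P$ and norm at most $(1+\|\delta\|)m$. Thus the eigenvalues of $\delta M(q)$ are integral over $P$, and they are uniformly bounded for any extension of the absolute value $e^{\deg}$. In characteristic zero they are also uniformly bounded when the variables are specialized to points of the unit torus where $\delta\neq0$. So the coefficients of the characteristic polynomial are elements of $P$ of bounded norm. There are finitely many such polynomials, and $\delta q$ is a root of one of them.\done

\head{Boxes.}Let $R_t$ be the set of sums of at most $2^t$ terms $\pm qr_i$ with $q\in Q$ and $|q|\leq t$. Its elements have size $O(t)$. Let $U_j(t)$ be the set of matrices in $U_j$ with entries in $R_t$, and let $U(t)=U_1(t)$. Since $R_sR_t\subseteq R_{s+t+O(1)}$, expanding a product of unipotent matrices shows:
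\begin{quote}
$(*)$ A product of at most $2^t$ factors $qu^{\pm1}q^{-1}$, with $u\in U(t)$, $q\in A$, and $|q|\leq t$, lies in $U(O(t))$.
\end{quote}
In particular, if $|uq|\leq t$ with $u\in U$ and $q\in A$, then $u\in U(O(t))$.

For $1\leq j\leq n$ we measure the size of $g=uq$ modulo $U_j$ by
$$\rho_j(g)=|q|+\max\{\sz(u_{\ell m})\mid0\leq m-\ell<j\},$$
and we write $\rho=\rho_n$. Then $\rho_j(gg')=O(\rho_j(g)+\rho_j(g'))$, $\rho_j(g^{-1})=O(\rho_j(g))$, and $\rho_j(g)\leq\rho(g)=O(|g|+1)$. Two applications of $(*)$ give

\state{Lemma 1.2(b).}{Let $z_0,\dots,z_N\in\Gamma$ with $N\leq2^t$. If $d(z_{i-1},z_i)\leq t$ and $d(\pi(z_0),\pi(z_i))\leq t$ for all $i$, then $\rho(z_0^{-1}z_N)=O(t)$.}

The next lemma detects the size of an element from its action by conjugation.

\state{Lemma 1.2(c).}{Let $g\in\Gamma$ and $j<n$. Suppose that for each $i<n$ there is a nonzero $a_i\in R$ with $\sz(a_i)\leq t$ and $\rho_{j+1}(g^{-1}e_i(a_i)g)\leq t$. Then $\rho_j(g)=O(t)$.}

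\pf Write $g=qu$ and $b_i=a_iq_{i+1,i+1}/q_{ii}$. For $\ell\leq i<m$, the $(\ell,m)$ entry of $g^{-1}e_i(a_i)g$ is $(u^{-1})_{\ell i}\,b_i\,u_{i+1,m}$. It has size at most $t$ if $m-\ell\leq j$.

The $(i,i+1)$ entry is $b_i$, so $|q|=O(t)$ by parts (3) and (4) of Lemma 1.2(a). Taking $\ell=i$ and dividing by $b_i$ bounds the required entries of $u$ in row $i+1$. Taking $(\ell,m)=(1,i+1)$ bounds $(u^{-1})_{1i}$ for $i\leq j$. The required entries in the first row are then bounded using $u_{1m}=-\sum_{i=2}^m(u^{-1})_{1i}u_{im}$.\done

\subsection{Diameter and expansion of boxes}

\state{Lemma 1.3(a).}{Every $w\in U_j(t)$ is a product of $O(t^{k-1})$ elements of $U_j$ of length $O(t)$. In particular $|w|=O(t^k)$.}

\pf Let $\zeta_1,\dots,\zeta_N$ be a symmetric generating set of $Q$. A \emph{string} is a sum $q\sum_{m=0}^{O(t)}a_m\zeta^m$ in which $|q|=O(t)$, the $a_m$ are bounded integers, and $\zeta$ is $p$ or one of the $\zeta_i$. If $b$ is a string, then $|e_\alpha(br_i)|=O(t)$ by Horner's rule. The matrix $w$ is a product of the $e_\alpha(w_\alpha)$ in a suitable order. So it suffices to write a sum $a$ of at most $2^t$ terms $\pm q$, $|q|\leq t$, as a sum of $O(t^{k-1})$ strings.

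Present $R^0$ as $\Z[X_1,\dots,X_N]/I$ with $X_i\mapsto\zeta_i$, and order monomials lexicographically. For a monomial $\mu$, let $c_\mu\geq0$ generate the ideal of coefficients of $\mu$ in those members of $I$ that involve no greater monomial. The terms $c_\mu\mu$ span an ideal, which is finitely generated. Hence there is a $B$ such that $c_\mu$ is unchanged when all exponents of $\mu$ that exceed $B$ are lowered to $B$.

For each $\mu$ with exponents at most $B$ and $c_\mu\neq0$, choose $f_\mu\in I$ with leading term $c_\mu\mu$. Give the variables positive integer weights so that the leading monomial of each $f_\mu$ is strictly its heaviest.

Represent $a$ by a polynomial of weight $O(t)$ and $\ell^1$-norm at most $2^t$. Go through the weights in decreasing order. At each weight, subtract multiples of the chosen polynomials so that every monomial $\mu$ of that weight with $c_\mu\neq0$ has coefficient less than $c_\mu$ in absolute value. Each of the $O(t)$ passes multiplies the $\ell^1$-norm by at most a constant. We end with a representative of weight $O(t)$ whose coefficient at $\mu$ is zero if $c_\mu=1$, bounded if $c_\mu>1$, and at most $e^{O(t)}$ in absolute value if $c_\mu=0$.

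The monomials are partitioned into finitely many sets on which $c_\mu$ has a constant value $c$, each consisting of a fixed monomial times all monomials in some set $J$ of variables.

If $c>1$, distinct finite subsets of such a set have distinct sums in $R$. This produces $2^{s^{\#J}}$ elements of size $O(s)$ for every $s$, so $\#J\leq k$ by Lemma 1.2(a)(2). The set therefore contributes $O(t^{k-1})$ strings.

If $c=0$, then $R$ has characteristic zero and the variables in $J$ have algebraically independent images, so $\#J\leq k-1$. The set contributes $O(t^{k-1})$ terms, and each becomes a string when its coefficient is written in base $p$.\done

\state{Lemma 1.3(b).}{For large $t$ there is a nonempty $F\subseteq U(O(t))$ with $\#(F\,U(t))\leq2\,\#F$.}

\pf The powers $U(t)^m$ with $m\leq2^t$ lie in $U(O(t))$, which has at most $\exp(O(t^k))$ elements. They cannot double at every step.\done

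Let $\mathcal G_{i,s}$ be the graph with vertex set $\Gamma$ in which $z$ is joined to $ze_i(\pm a)$, by an edge labelled $a$, for each $a\in S_s$. The following is a version of Erschler's argument.

\state{Lemma 1.3(c).}{Let $s$ be large. Let $W\subseteq\Gamma$ be finite, and let $W'$ consist of $W$ and its neighbors in $\mathcal G_{i,s}$. If $\#W'<2\,\#W$, then from some vertex one can reach more than $2^{s^k/10}$ vertices by paths in $W'$ with at most $s^k$ edges.}

\pf The set $W'$ spans more than $s^k\,\#W'/4$ edges. Repeatedly deleting vertices of degree at most $s^k/4$ therefore leaves a nonempty subgraph, in which each vertex meets at least $m=\lceil s^k/8\rceil$ labels. The paths from one of its vertices that have $\lfloor m/2\rfloor$ edges and no repeated label realize at least $\binom m{\lfloor m/2\rfloor}\geq2^m/(m+1)$ sets of labels. By independence, different sets give different endpoints.\done

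\section{Some quasi-isometries of $\Gamma$}

Ring automorphisms act on $\Gamma$ entry by entry. The diagram automorphism is inverse transpose followed by conjugation by the antidiagonal permutation matrix. Together with left translations, these give an action of $G$ on $\Gamma$ by quasi-isometries.

A \emph{flat} is a coset $uA$ with $u\in U$. For $w\in U$, let $A_w$ be the centralizer of $w$ in $A$. It is the intersection of the groups $\ker\alpha$ with $w_\alpha\neq0$. Two distinct roots are linearly independent, so $A/A_w$ has the same rank as $Q$ exactly when $w$ is a nontrivial elementary matrix.

\state{Lemma 2(a).}{For $T\geq|w|$, the set $\{q\in A\mid d(uq,uwA)\leq T\}$ is at finite Hausdorff distance from $A_w$. In particular, distinct flats are at infinite Hausdorff distance.}

\pf Since $\pi$ does not increase distances,
\begin{equation}\label{flat}
d(uq,uwA)\leq|q^{-1}wq|\leq2\,d(uq,uwA).
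\end{equation}
Each value of $q^{-1}wq$ is taken on a single coset of $A_w$.\done

\state{Lemma 2(b).}{A $\kappa$-quasi-isometry $\phi$ that maps every flat into its own $O(1)$-neighborhood is within $O(1)$ of the identity.}

\pf A point $x$ lies on $xA$ and is within distance $1$ of each flat $xe_i(1)A$. So $\phi(x)$ is within $O(1)$ of a point $xq$ that is within $O(1)$ of each $xe_i(1)A$. By (\ref{flat}), $|q^{-1}e_i(1)q|=O(1)$ for all $i$, and hence $|q|=O(1)$.\done

\state{Lemma 2(c).}{The homomorphism $G\to\QI(\Gamma)$ is injective.}

\pf The group $G$ permutes the flats, so an element $\gamma\sigma$ of the kernel, with $\gamma\in\Gamma$ and $\sigma$ one of the automorphisms above, fixes them all. Thus $\gamma\in A$ and $\gamma\sigma(u)\gamma^{-1}=u$ for all $u\in U$. As $\sigma$ preserves each root group, it lies in $\Aut(R)$. Taking $u=e_i(1)$ gives $\gamma=1$, and then $\sigma=1$.\done

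\section{All quasi-isometries of $\Gamma$}

In this section $\phi:\Gamma\to\Gamma$ is a $\kappa$-quasi-isometry and $h=\pi\circ\phi$. Precomposing $\phi$ with a left translation does not change $\kappa$, so we may move any base point to $1$.

\subsection{Heights do not drift across a box}

By Lemma 1.3(a), the image of a translate of $U(t)$ has diameter $O(t^k)$. The main step of the paper is to show that it is much smaller when measured by $\rho$.

\state{Lemma 3.1(a).}{If $x\in\Gamma$ and $w\in U(t)$, then $\rho\big(\phi(x)^{-1}\phi(xw)\big)=o(t^k)$.}

\pf We treat $w\in U_j(t)$ by downward induction on $j$, the case $j=n$ being trivial. It suffices to prove that
\begin{equation}\label{drift}
d\big(h(x),h(xw)\big)=o(t^k)\qquad\text{for }w\in U_j(t).
\end{equation}
Indeed, the partial products of the factorization in Lemma 1.3(a) lie in $U_j(O(t))$. We can apply (\ref{drift}) to them and then use Lemma 1.2(b). Here and below we use that $t=o(t^k)$.

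Fix a positive integer $L$, put $s=\lceil t/L^2\rceil$, and let $t\to\infty$. In this proof, rates in $o(\cdot)$ may depend on $L$, but constants in $O(\cdot)$ do not. The constants $C_1$, $C_2$, and $\eta>0$ chosen below are also independent of $L$.

Take $F$ from Lemma 1.3(b) with parameter $C_1Ls$, and let
$$Y=\{uq\mid u\in F,\ q\in A,\ |q|\leq s\}.$$
By Lemma 1.3(a), each $y\in Y$ has length $O((Ls)^k)=O(t^k/L)$. Let $D$ be the rank of $A$. We claim that if $v\in U_j(O(t))$ and $|v|\leq\eta s^k$, then for all $x$,
\begin{equation}\label{avg}
\frac1{\#Y}\sum_{y\in Y}d\big(h(xy),h(xvy)\big)=O(L^{2D}2^{-L}s^k)+o(t^k).
\end{equation}

Assume this for the moment. Grouping the factors from Lemma 1.3(a) expresses $w$ as a product of $O(t^k/s^k)=O(L^{2k})$ such elements $v$. We sum (\ref{avg}) along this product and add the cost of moving from $x$ to $xy$ and from $xwy$ to $xw$. This gives
$$d\big(h(x),h(xw)\big)=O\big((L^{-1}+L^{2D}2^{-L})\,t^k\big)+o(t^k).$$
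Since $L$ is arbitrary, (\ref{drift}) follows. It remains to prove (\ref{avg}), and we may take $x=1$.

\head{Colors.}Give $y=uq\in Y$ the \emph{color} $g(y)=\phi(uq)^{-1}\phi(uvq)$. For large $t$,
$$|g(y)|\leq\kappa(|v|+2s)+\kappa\leq2\kappa\eta s^k.$$
Choose $\eta$ so small that there are at most $2^{s^k/20}$ colors.

Define an $O(1)$-quasi-isometry by $\psi(z)=\phi(v\bar\phi(z))$. We have $uvq=vy\cdot c$, where $c=q^{-1}u^{-1}v^{-1}uvq\in U_{j+1}(O(t))$. By induction,
\begin{equation}\label{color}
\psi(\phi(y))=\phi(y)\,g(y)\,\epsilon(y)\qquad\text{with }\rho(\epsilon(y))=o(t^k).
\end{equation}
In particular, $d(h(y),h(vy))\leq|\pi(g(y))|+o(t^k)$.

\head{Partners.}Call $y,y'\in Y$ \emph{$i$-partners} if they have the same color $g$, and $\phi(y)$ and $\phi(y')$ are distinct and are joined by a path in $\mathcal G_{i,s}$ that has at most $2s^k+2L$ edges and whose image under $\pi\circ\psi$ has diameter at most $C_2Ls$.

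In that case $\phi(y')=\phi(y)e_i(a)$ with $a\neq0$ and $\sz(a)=O(t)$. Lemma 1.2(b) gives $\rho\big(\psi(\phi(y))^{-1}\psi(\phi(y'))\big)=O(t)$, so $\rho(g^{-1}e_i(a)g)=o(t^k)$ by (\ref{color}). Hence if $y$ has an $i$-partner for every $i$, then $|\pi(g(y))|=o(t^k)$ by the case $j=1$ of Lemma 1.2(c). For the other $y$ we still have $|\pi(g(y))|=O(s^k)$.

So fix $i$, and let $E\subseteq Y$ be the set of points with no $i$-partner. We need only show that $\#E=O(L^{2D}2^{-L}\,\#Y)$.

\head{Few points lack a partner.}Identify $A$ with the product of $\Z^D$ and a finite group, and partition it into preimages $\Delta$ of cubes of side $s$. Let
$$W^0_\Delta=\{z\in\phi(E)\mid\pi(\psi(z))\in\Delta\},$$
and let $W^m_\Delta$ be its $m$-neighborhood in $\mathcal G_{i,s}$. Edges of this graph have length $O(s)$ in $\Gamma$. We may therefore choose $C_2$ so that $\pi(\psi(W^L_\Delta))$ has diameter at most $C_2Ls$.

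We claim that $\#W_\Delta^{m+1}\geq2\,\#W_\Delta^m$ for $m<L$. If not, Lemma 1.3(c) gives more than $2^{s^k/10}$ vertices, any two of which are joined in $W^L_\Delta$ by a path with at most $2s^k$ edges. Each is within $L$ edges of $W^0_\Delta$, and a ball of radius $L$ in $\mathcal G_{i,s}$ has at most $(2s^k+1)^L$ vertices. For large $t$ we obtain more than $2^{s^k/20}$ points of $W_\Delta^0$, any two of which are joined in $W^L_\Delta$ by a path with at most $2s^k+2L$ edges. Choose a preimage in $E$ of each. Two of these have the same color, so they are partners, which is a contradiction.

A point lies in $O(L^D)$ of the sets $W^L_\Delta$. Thus
$$2^L\,\#\phi(E)\leq\sum_\Delta\#W_\Delta^L=O(L^D)\,\#\bigcup_\Delta W^L_\Delta .$$
The map $\bar\phi$ takes this union into the $O(Ls)$-neighborhood of $Y$, with a constant independent of $C_1$. If $C_1$ is large enough, that neighborhood lies in $F\,U(C_1Ls)\,\{q\in A\mid|q|=O(Ls)\}$, which has $O(L^D\,\#Y)$ elements. Since $\phi$ and $\bar\phi$ are $O(1)$-to-one, the required bound on $\#E$ follows.\done

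\subsection{Heights are respected up to a sublinear error}

\state{Lemma 3.2(a).}{If $x\in\Gamma$, $w\in U_j$, and $|w|\leq T$, then $\rho_j\big(\phi(x)^{-1}\phi(xw)\big)=o(T)$. In particular, $d(h(x),h(xw))=o(T)$ for all $w\in U$ with $|w|\leq T$.}

\pf We again use downward induction on $j$ and take $x=1$. Put $\psi(\cdot)=\phi(w\bar\phi(\cdot))$, $z=\phi(1)$, and $g=z^{-1}\psi(z)$. It suffices to show that $\rho_j(g)=o(T)$.

Let $t$ be least such that $2^{t^k}$ exceeds the cardinality of a ball of radius $2\kappa T$ in $\Gamma$. Then $t^k=O(T)$. Fix $i$, let $a$ range over the $2^{t^k}$ sums of subsets of $S_t$, and put $z_a=ze_i(a)$. Write $\bar\phi(z_a)=u_aq_a$ with $u_a\in U$ and $q_a\in A$. Lemma 1.3(a) gives $|u_a|=O(T)$. Lemma 3.1(a), applied to $\bar\phi$ and to $\psi$, gives
$$|q_a|=o(T)\qquad\text{and}\qquad\psi(z_a)=zg\theta_a\ \text{ with }\rho(\theta_a)=o(T).$$

Let $g_a=z_a^{-1}\phi(u_awq_a)$. The points $u_awq_a$ and $wu_aq_a$ differ on the right by an element of $U_{j+1}$ of length $O(T)$. By induction, $\psi(z_a)=z_ag_a\epsilon_a$ with $\rho_{j+1}(\epsilon_a)=o(T)$. Thus $e_i(a)g_a=g\theta_a\epsilon_a^{-1}$.

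For large $T$ we have $|g_a|\leq\kappa(T+2|q_a|)+O(1)\leq2\kappa T$. So $g_a=g_b$ for some $a\neq b$, and then
$$g^{-1}e_i(a-b)g=\theta_a\epsilon_a^{-1}\epsilon_b\theta_b^{-1}.$$
The right side has $\rho_{j+1}=o(T)$, and $\sz(a-b)=O(t)=o(T)$. As $i$ was arbitrary, Lemma 1.2(c) applies.\done

\subsection{Flats are mapped to flats}

For $u\in U$, define $\beta_u:A\to A$ by $\beta_u(q)=h(uq)$.

\state{Lemma 3.3(a).}{The map $\beta_u$ is an $O(1)$-quasi-isometry.}

\pf The upper bound is clear. Let $T=d(q,q')\geq1$, and write $\phi(uq')=\phi(uq)wq''$ with $w\in U$ and $q''\in A$. Then $|q''|=d(\beta_u(q),\beta_u(q'))$ and $|w|=O(T)$. The height of $\bar\phi(\phi(uq)w)$ is within $O(|q''|+1)$ of $q'$. By Lemma 3.2(a) it is within $o(T)+O(1)$ of $q$. Hence $T=O(|q''|+1)$. Finally, a quasi-isometric embedding of a Euclidean space in itself is coarsely onto, with a uniform constant, by the usual degree argument (see \cite{DK}).\done

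Composing $q\mapsto\phi(uq)$ with a coarse inverse of $\beta_u$, we see that $\phi(uA)$ is within Hausdorff distance $O(1)$ of the image of an $O(1)$-Lipschitz section of $\pi$. For $\Z[1/p]$, points of $\R\times\Q_p$ give rise to such sections. The next lemma explains why no completions appear in higher dimension.

\state{Lemma 3.3(b).}{Let $\alpha$ be a root and $F\subseteq R$ a finite set. Suppose that $f:A\to R$ satisfies $f(q')-f(q)\in\alpha(q)F$ whenever $d(q,q')=1$. Then there is an $a\in R$ with $f(q)-a\in\alpha(q)F'$ for all $q$, where $F'$ is a finite set depending only on $F$.}

\pf Put $x=\xi_1$ and $y=\xi_k$. Then $y$ has infinite order, and $x$ is transcendental over the field $K_1$ generated by $y$. Choose $\tilde x,\tilde y\in A$ mapping to $x,y$ under $\alpha$. For $q\in A$ define
$$f_q(i,j)=\alpha(q)^{-1}\big(f(q\tilde x^i\tilde y^j)-f(q)\big).$$
The increments of $f_q$ from $(i,j)$ to its neighbors in $\Z^2$ lie in $x^iy^jF_1$, for a finite set $F_1$ depending only on $F$. The $K_1[x^{\pm1}]$-module generated by $F_1$ is free, so it equals $\bigoplus_mx^mV$ for a $K_1$-subspace $V$ of $K$. Choose $b$ and a finite set $F_2=-F_2\subseteq V$ containing $0$ with $F_1\subseteq\sum_{|m|<b}x^mF_2$.

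Write $f_q=\sum_mx^mc_m$ with $c_m:\Z^2\to V$. The increments of $c_m$ at $(i,j)$ lie in $y^jF_2$, and they vanish if $|i-m|\geq b$. So $c_m$ has constant values $c^+_m$ on the half-plane $i\geq m+b$ and $c^-_m$ on the half-plane $i\leq m-b$. Walking along a row shows that $c_m(i,j)-c_m^+\in y^jF_3$, where $F_3$ is the set of sums of $2b$ elements of $F_2$. In particular, $c_m^--c_m^+\in y^jF_3$ for every $j$, which forces $c_m^-=c_m^+$. As $c_m(0,0)=0$, this value is zero for $|m|\geq b$. Therefore
$$f_q(i,j)-\sum_mx^mc_m^+\in x^iy^jF',\qquad F'=\sum_{|m|<b}x^mF_3.$$

We have found $a_q\in K$ with $f(q\tilde y^j)-a_q\in\alpha(q)y^jF'$ for all $j$. If $d(q,q')=1$, then $y^{-j}(a_q-a_{q'})$ stays in a finite set as $j$ varies, so $a_q=a_{q'}$. Call the common value $a$. Then $f(q)-a\in\alpha(q)F'$ for all $q$.

It remains to see that $a\in R$. We have $Qa\subseteq R-F'$, so a finite-index subgroup of $Q$ fixes $a$ modulo $R$. Let $I=\{r\in R\mid ra\in R\}$. Then $Q$ has finite image in $R/I$, so $R/I$ is a finitely-generated abelian group. It is killed by $p^m-1$ for some $m\geq1$, so it is finite. A height-one prime of $R$ has a quotient of dimension $k-1\geq1$, so it cannot contain $I$. Since $R$ is the intersection of its localizations at height-one primes, $a\in R$.\done

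\state{Lemma 3.3(c).}{There is a bijection $\Phi:U\to U$ such that $\phi(uA)$ is within Hausdorff distance $O(1)$ of $\Phi(u)A$ for every $u$.}

\pf We show that an $O(1)$-Lipschitz section $q\mapsto f(q)q$ with $f:A\to U_j$ is within $O(1)$ of a flat, by downward induction on $j$. For each root $\alpha$ on the $j$th superdiagonal, the entry $f_\alpha$ satisfies the hypothesis of Lemma 3.3(b), which provides $a_\alpha\in R$. Taking products over these roots, put
$$v=\prod e_\alpha(a_\alpha),\qquad b(q)=\prod e_\alpha\big(\alpha(q)^{-1}(a_\alpha-f_\alpha(q))\big).$$
Then $|b(q)|=O(1)$, and $q\mapsto v^{-1}f(q)\,q\,b(q)$ is an $O(1)$-Lipschitz section with unipotent part in $U_{j+1}$. This completes the induction.

So $\Phi$ exists. It is unique by Lemma 2(a), and $\bar\phi$ provides its inverse.\done

Note that $\phi(uq)$ is within $O(1)$ of $\Phi(u)\beta_u(q)$. By Lemma 2(b), to prove that $\phi$ lies in $G$ it is enough to compose it with elements of $G$ until $\Phi$ is the identity.

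\subsection{Proof of Theorem A}

Let $n\geq3$. After a left translation, $\Phi(1)=1$.

\head{Roots are permuted.}Let $w\in U$ and $w'=\Phi(u)^{-1}\Phi(uw)$. By Lemma 2(a), $\beta_u(A_w)$ is at finite Hausdorff distance from $A_{w'}$, so $A_w$ and $A_{w'}$ have the same rank. Hence if $w=e_\alpha(a)\neq1$, then $w'$ is a nontrivial elementary matrix. Its root $\tau(\alpha)$ is determined by $\beta_u(\ker\alpha)$, so it does not depend on $a$.

For fixed $u$, Lemma 3.2(a) applied to $uq=q\cdot q^{-1}uq$ gives $d(\beta_u(q),\beta_1(q))=o(|q|)$. Kernels of distinct roots diverge linearly, so $\tau(\alpha)$ does not depend on $u$ either. The same applies to $\bar\phi$, so $\tau$ is a permutation. We write
$$\Phi(ue_\alpha(a))=\Phi(u)\,e_{\tau(\alpha)}\big(\lambda_\alpha(u,a)\big).$$

\head{Relations are preserved.}Let $\alpha\neq\alpha'$ and let $a,b\neq0$. If $\alpha+\alpha'$ is not a root, apply $\Phi$ to $ue_\alpha(a)e_{\alpha'}(b)=ue_{\alpha'}(b)e_\alpha(a)$, cancel $\Phi(u)$, and compare entries. We find
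\begin{equation}\label{inv}
\lambda_\alpha(ue_{\alpha'}(b),a)=\lambda_\alpha(u,a),\qquad\lambda_{\alpha'}(ue_\alpha(a),b)=\lambda_{\alpha'}(u,b).
\end{equation}

If $\gamma=\alpha+\alpha'$ is a root, order $\alpha,\alpha'$ so that
$$ue_\alpha(a)e_{\alpha'}(b)=ue_{\alpha'}(b)e_\alpha(a)e_\gamma(ab).$$
Applying $\Phi$ shows that a nontrivial element of the root group of $\tau(\gamma)$ lies in the group generated by the root groups of $\tau(\alpha)$ and $\tau(\alpha')$. So $\tau(\gamma)=\tau(\alpha)+\tau(\alpha')$. Thus $\tau$ comes from a symmetry of the Dynkin diagram, and after composing with the diagram automorphism if necessary, $\tau$ is the identity. Comparing entries now gives (\ref{inv}) in this case too. Using (\ref{inv}) for $\gamma$, it also gives
\begin{equation}\label{mult}
\lambda_\gamma(u,ab)=\lambda_\alpha(u,a)\,\lambda_{\alpha'}(u,b).
\end{equation}

By (\ref{inv}), multiplying $u$ on the right by an elementary matrix leaves at least two of the three nonzero terms in (\ref{mult}) unchanged. So it leaves all three unchanged. Since $n\geq3$, every root occurs in some such triple. Hence no $\lambda_\alpha$ depends on $u$. It follows that $\Phi$ is an automorphism of $U$ and that each $\lambda_\alpha$ is an additive bijection of $R$.

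\head{A ring automorphism.}As $\lambda_\gamma$ is onto, (\ref{mult}) shows that $\lambda_\alpha(1)$ and $\lambda_{\alpha'}(1)$ are units. Left translation by $q\in A$ acts on flats by $u\mapsto quq^{-1}$. So we can arrange that $\lambda_\alpha(1)=1$ for all simple roots, and hence for all roots. Then (\ref{mult}) shows that the $\lambda_\alpha$ all coincide and are multiplicative. Thus $\Phi$ is induced by an element of $\Aut(R)$. With Lemma 2(c), this proves Theorem A.\done

\subsection{Proof of Theorem B}

Let $n=2$, so that $U=R$ and $A=Q$. Suppose first that every finite-index subgroup of $Q$ generates $K$. Then $K$ has characteristic zero, since in characteristic $\ell$ the $\ell$th powers form a proper subfield.

\state{Lemma 3.5(a).}{If $\Theta:R^0\to K$ is additive and $c(q)=\Theta(q)/q$ takes finitely many values on $Q$, then $c$ is constant.}

\pf Embed $K$ in $\C$. Let the group ring $\C[Q]$ act on functions on $Q$ by translation, and write $[q]$ for its basis elements.

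First let $b:Q\to\Z$ be bounded, and let $Z\subseteq\operatorname{Hom}(Q,\C^\times)$ be the zero set of its annihilator in $\Q[Q]$. We claim that characters of finite order are Zariski dense in $Z$. Following Kari-Szabados, suppose that $f=\sum n_q[q]\in\Z[Q]$ kills $b$. For a prime $\ell$ we have $\sum n_q[q^\ell]\equiv f^\ell$ modulo $\ell$. So the function $\sum n_q[q^\ell]\,b$ is divisible by $\ell$. It is bounded independently of $\ell$, so it vanishes for large $\ell$.

Applying this to generators of the annihilator shows that $Z$ is stable under $\chi\mapsto\chi^\ell$ for all primes greater than some $\ell_0$. So if $\chi\in Z$, then $Z$ contains the Zariski closure of $\{\chi^{1+m\ell_0!}\mid m\geq0\}$. This closure is a union of components of the algebraic group generated by $\chi$, so its torsion points are dense. The claim follows.

Now let $N$ be the $\Q[Q]$-module generated by the indicator functions of the level sets of $c$. Then $c\in N\otimes\C$. An associated prime $\mathfrak P$ of $\C[Q]c$ is associated to $N\otimes\C$, so it is minimal over an associated prime of $N$. Its zero set is therefore a component of a set $Z$ as above.

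Let $\chi$ be a character of finite order in this component. If $\sum n_iq_i=0$ in $R$ with $n_i\in\Z$, then $\sum n_iq_i[q_i]$ kills $c$, because $\Theta$ is additive. So $\sum n_iq_i\chi(q_i)=0$. Hence $q\mapsto\chi(q)q$ extends to a ring homomorphism $R^0\to\C$. It is the identity on $\ker\chi$, which generates $K$, so $\chi=1$.

Thus $\mathfrak P$ is the augmentation ideal, and a power of that ideal kills $c$. So $c$ is polynomial along every coset of a cyclic subgroup. Being bounded, it is constant.\done

\head{The map $\Phi$ is additive.}We may assume $\Phi(0)=0$. For $r\in R$, the points at height $q$ on the flats $u$ and $u+qr$ are at distance $|e_1(r)|$. Hence there is a finite set $F_r$ with
\begin{equation}\label{lamp}
\Phi(u+qr)-\Phi(u)\in\beta_u(q)F_r\qquad\text{for all }u\in R,\ q\in Q.
\end{equation}
Let $w=qr_i$, $w'=q'r_j$, and $T=d(q,q')$, and put
$$a=\Phi(u+w+w')-\Phi(u+w')-\Phi(u+w)+\Phi(u).$$
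By Lemma 3.2(a), $d(\beta_{u+w'}(q),\beta_u(q))=o(T)$. So (\ref{lamp}) gives $\sz(a/\beta_u(q))=o(T)$. In the same way $\sz(a/\beta_u(q'))=o(T)$. If $a\neq0$, then parts (3) and (4) of Lemma 1.2(a) give $d(\beta_u(q),\beta_u(q'))=o(T)$. For large $T$ this contradicts Lemma 3.3(a).

So $u\mapsto\Phi(u+w)-\Phi(u)$ is invariant under translation by $q'r_j$ for all but finitely many $q'$. These elements generate $R$ additively, because $q'=p^m(p^{-m}q')$. Hence the function is constant for each $w=qr_i$, and $\Phi$ is additive.

\head{The map $\Phi$ is semilinear.}For $b\in R$, put $\Theta(a)=\Phi(b\,\Phi^{-1}(a))$. The maps $\beta_0$ for $\phi$ and for $\bar\phi$ are coarse inverses. So (\ref{lamp}), applied to $\bar\phi$ and then to $\phi$, shows that $q\mapsto\Theta(qr)/q$ takes finitely many values for each $r\in R$. By Lemma 3.5(a), $\Theta$ is $R^0$-linear. As $R^0$ has fraction field $K$, the map $\Theta$ is multiplication by an element $\sigma(b)\in R$.

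The map $\sigma$ is a ring homomorphism, and $\bar\phi$ provides its inverse. Finally $\Phi(b)=\sigma(b)\Phi(1)$, and $\Phi(1)$ is a unit because $\Phi$ is onto. So $\phi$ lies in $G$.

\head{The converse.}Suppose that a finite-index subgroup $Q_0\leq Q$ generates a ring $R'$ with fraction field $K'\neq K$. Since $R$ is finite over $R'$, there is a nonzero $K'$-linear map $\mu:K\to K'$ with $\mu(1)=0$ and $\mu(R)\subseteq R'$. The maps $1+r\mu$ with $r\in R'$ define infinitely many automorphisms of $R\rtimes Q_0$, and so quasi-isometries of $\Gamma$. They act differently on flats, and they fix every flat indexed by $R'$. But the elements of $G$ that fix these flats lie in the finite group $\Aut(K/K')$.\done

\section{Groups that are their own quasi-isometry groups}

\subsection{Proof of Theorem C}

\head{The examples.}For $m\geq1$, let $Q'=\langle m!,X,X+1,\dots,X+m\rangle\leq\Q(X)^\times$, and let $R'$ be the ring it generates. Kropholler-Mullaney show that the finitely-presented group $R'\rtimes Q'$ is of type $FP_{m+1}$ \cite{KM}. It is therefore of type $F_{m+1}$. For $m=1$ it is Baumslag's group \cite{Ba}.

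Let $c$ be a positive integer, $f=2(X^2+c)$, and $R=R'[1/f]$. This is a localization of $\Z[X]$ that satisfies our standing hypotheses. The group $R\rtimes\langle Q',f\rangle$ is an ascending HNN extension of $R'\rtimes Q'$, and it is normal in $\Gamma=R\rtimes R^\times$ with finitely-generated abelian quotient. So $\Gamma$ is of type $F_{m+1}$.

A finite-index subgroup of $R^\times$ contains $X^N$ and $(X+1)^N$ for some $N\geq1$. A conjugate of $X$ over the field they generate has the form $\omega X$ with $\omega^N=1$ and $(\omega X+1)^N=(X+1)^N$. This forces $\omega=1$, so Theorem B applies.

An automorphism of $R$ is a rational M\"obius transformation that preserves both $\{\infty,0,-1,\dots,-m\}$ and $\{\pm\sqrt{-c}\}$. Finitely many transformations preserve the first set, and $X\mapsto-X$ is not among them. Only $X\mapsto\pm X$ preserves the second set for two values of $c$. So $\Aut(R)=1$ for large $c$, and then $\QI(\Gamma)=\Gamma$.

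For $m=1$ we may take $c=2$. Indeed, the five nontrivial symmetries of $\{\infty,0,-1\}$ send $\sqrt{-2}$ to points of squared modulus $3,\frac12,\frac13,\frac23,\frac32$.

\head{Groups of type $F_\infty$.}Let $\Lambda$ be infinite, solvable, and of type $F_\infty$. By Kropholler's theorem \cite{Kr}, $\Lambda$ has a finite-index subgroup of finite cohomological dimension, and we pass to it. The last nontrivial term $V$ of the derived series is then torsion-free abelian of finite rank, say $\Z^r\leq V\leq\Q^r$.

Let $W=\R^r\times\overline V$, where $\overline V$ is the closure of $V$ in the $r$th power of the finite adeles. The conjugation action of $\Lambda$ on $V$ extends to $W$. The diagonal copy of $V$ is discrete, and $W=V+\Omega$ for the compact set $\Omega=[0,1]^r\times\widehat\Z^r$.

For $\omega\in W$ and $g\in\Lambda$, choose $v_\omega(g)\in V$ with $g^{-1}\cdot\omega-v_\omega(g)\in\Omega$, and set $\phi_\omega(g)=g\,v_\omega(g)$. For a generator $e$, the element $e\cdot v_\omega(ge)-v_\omega(g)$ lies in the finite set $V\cap(\Omega-e\cdot\Omega)$. So $\phi_\omega$ is Lipschitz. Since $V$ acts trivially on $W$, the map $\phi_\omega\phi_{\omega'}$ is a bounded distance from $\phi_{\omega+\omega'}$. We obtain a homomorphism $W\to\QI(\Lambda)$. Its kernel consists of the points with relatively compact orbits, so it is a countable union of closed sets.

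Suppose that $\QI(\Lambda)$ is countable. By Baire's theorem the kernel is open, so it contains a nontrivial $z\in V$. Then $z$ has a finite conjugacy class, and after passing to a finite-index subgroup, $z$ is central. If $\langle z\rangle$ has finite index, then $\QI(\Lambda)$ contains all dilations of $\R$. Otherwise the maps
$$g\mapsto g\,z^{\lfloor c\,d(g,\langle z\rangle)\rfloor},\qquad c\in\R,$$
are pairwise inequivalent quasi-isometries. Either case is a contradiction.\done

\subsection{Proof of Corollary D}

A quasi-isometry $f:\Lambda\to\Gamma$ turns the left translations of $\Lambda$ into $\kappa$-quasi-isometries $\phi_\lambda$ of $\Gamma$, for a single $\kappa$. This gives a homomorphism $\theta:\Lambda\to\QI(\Gamma)=G$.

The automorphism of $A\otimes\R$ induced by $\theta(\lambda)$ has norm $O(1)$, and only finitely many automorphisms of $A$ have this property. Also $G/\Gamma$ acts on $A$ with finite kernel, because $K$ is finite over the fraction field of $R^0$. So $\theta(\Lambda)\leq\Gamma\rtimes H$ for a finite group $H$.

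The maps $\theta(\lambda)^{-1}\phi_\lambda$ are then $O(1)$-quasi-isometries that induce the identity on the set of flats. By Lemmas 3.3(c) and 2(b), they are uniformly close to the identity. Hence $\lambda\mapsto\theta(\lambda)f(1)$ is a bounded distance from $f$. So $\theta:\Lambda\to\Gamma\rtimes H$ is a quasi-isometry, and it has finite kernel and finite-index image.\done

\subsection{Remarks on the hypotheses}

\head{Rings that are not integrally closed.}Integral closedness was used only at the end of Lemma 3.3(b), to know that $R$ equals
$$R^+=\{a\in K\mid Ia\subseteq R\text{ for some finite-index ideal }I\subseteq R\}.$$
For any finitely-generated domain satisfying (\emph{i})--(\emph{iii}), that argument shows that the ring $R^+$ lies in the normalization of $R$. So $R^+$ is a finite $R$-module, $R^+/R$ is finite, and $(R^+)^+=R^+$. Since $\B_n(R)$ contains a finite-index congruence subgroup of $\B_n(R^+)$, Theorems A and B hold for all such domains once $R$ is replaced by $R^+$.

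\head{Rings with no invertible prime.}Theorem E shows that hypothesis (\emph{i}) is needed in Theorem A. Hypothesis (\emph{ii}) cannot be deleted either. For $R=\Z[X^{\pm1}]$, conjugation by $e_{(1,n)}(1/(X-1))$ preserves a finite-index subgroup of $\Gamma$. The resulting quasi-isometry does not keep $A$ within a bounded distance of any flat, so it is not in $G$. We do not compute the quasi-isometry group for such rings.

\end{document}
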